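\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\mathsf{P}}
\newcommand{\Cmax}{C_{\mathsf{max}}}
\newcommand{\Prec}{\mathsf{prec}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}

\title{Polynomial Hardness of Scheduling With\\ Non-Uniform Communication Delays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In scheduling with non-uniform communication delays, each precedence constraint between two jobs carries a delay that is incurred only if the jobs run on different machines, and the goal is to minimize the makespan. The strongest known hardness of approximation for this problem is logarithmic and assumes that NP has no quasi-polynomial time algorithms. We prove that the problem is NP-hard to approximate within $n^{\gamma}$ for an absolute constant $\gamma>0$, even when all $n$ jobs have unit length. For every fixed number $m$ of machines, we show that the trivial approximation factor $m$ is optimal unless P${}={}$NP.

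The earlier super-constant lower bounds pass through Unique Machine Precedence constraints Scheduling (UMPS), which was conjectured to be polynomially hard for unit-length jobs. We refute this conjecture, unless NP${}={}$ZPP, with an $O(\log^5 n)$-approximation. Our reduction starts instead from a problem on monotone formulas, whose hardness we prove using the polynomial Freiman--Ruzsa theorem.
\end{abstract}

\section{Introduction}

We consider makespan minimization on identical machines when moving data between machines takes time, a model that goes back to Rayward-Smith~\cite{RS87} and Papadimitriou and Yannakakis~\cite{PY90}. There are $n$ jobs with lengths $p_j$ and a partial order $\prec$. Each pair $j\prec k$ carries an integer delay $c_{jk}\ge0$. Job $k$ may start as soon as $j$ finishes if the two run on the same machine, and only $c_{jk}$ time units later otherwise. Jobs are neither preempted nor duplicated. We write $\p\infty\mid\Prec,c_{jk}\mid\Cmax$ when any number of machines may be used, and replace $\p\infty$ by $\p m$ when there are $m$ machines.

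The approximability of this model appears in the lists of open problems of Schuurman and Woeginger~\cite{SW99} and Bansal~\cite{Ban17}. Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski and Zhang~\cite{DKRSTZ22} ruled out a $(\log n)^{1-\epsilon}$-approximation, using jobs of different lengths and assuming $\mathsf{NP}\nsubseteq\mathsf{ZTIME}(n^{(\log n)^{O(1)}})$. For unit lengths, Guruswami, Ren and Tang~\cite{GRT26} recently proved NP-hardness of every constant factor, and hardness of some factor $(\log n)^{\Omega(1)}$ under a quasi-polynomial time assumption. These are the strongest bounds we know of, and they leave room for a polylogarithmic approximation. Our main result excludes it.

\begin{theorem}\label{thm:main}
There is an absolute constant $\gamma>0$ such that $\p\infty\mid\Prec,p_j=1,c_{jk}\mid\Cmax$ is NP-hard to approximate within a factor $n^\gamma$. This holds even if the delays take only three values, all at most $n$.
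\end{theorem}

With $m$ machines available, running all the jobs on one of them is an $m$-approximation. The same reduction shows that this cannot be improved.

\begin{theorem}\label{thm:m}
For all constants $m\ge2$ and $\epsilon>0$, the problem $\p m\mid\Prec,p_j=1,c_{jk}\mid\Cmax$ is NP-hard to approximate within a factor $m-\epsilon$.
\end{theorem}

\subsection{Our Techniques}

We reduce through a problem that we call Minimum Width Satisfying Assignment (MWSA). The variables of a monotone formula are divided into groups, and the formula must be satisfied with few true variables in every group. The proof has two steps.

\begin{enumerate}
\item We reduce MWSA to scheduling. A monotone formula is a series-parallel graph, and its satisfying assignments are cuts. Assigning the vertices to machines produces a cut, and the precedence constraints add up the delays of the cut variables within each group. To keep jobs together we use the dummy jobs with large delays of~\cite{DKRSTZ22}. Series-parallel graphs were used for the hardness of min-max cuts by Kasperski and Zieli\'nski~\cite{KZ09}.

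\item We prove that MWSA is NP-hard with a polynomial gap. The formula describes a game in which a verifier asks for linear functions of an assignment, and a prover must take each answer from a list of at most $K$ values fixed in advance. For the formula to have size $K^{O(1)}$, the players may exchange only $O(B)$ bits, where $B\approx\log K$. We show that this suffices to bind the prover to a string of $K$ bits. First we bind $B\log B$ bits, using a rank-metric code and the polynomial Freiman--Ruzsa theorem~\cite{GGMT25}. We then prove a bootstrapping lemma that increases the length exponentially, and apply it twice.
\end{enumerate}

The second step borrows several ideas. The passage from additive structure to linear maps follows Gowers~\cite{Gow98} and Samorodnitsky~\cite{Sam07}. The bootstrapping uses a tree of fingerprints in the manner of Merkle~\cite{Mer87}, and it selects one polynomial from a list by a random evaluation, as in~\cite{BGKS20}. Tables of Reed--Solomon evaluations also drive recent polynomial hardness results for lattice problems (see~\cite{HS26} and its references). Those reductions impose global linear constraints on the tables, which we do not have in a monotone formula. We use no PCP theorem, and in particular we do not assume the Sliding Scale Conjecture~\cite{BGLR93}.

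Our second contribution explains why a new route is needed. Both~\cite{DKRSTZ22} and~\cite{GRT26} reduce from UMPS, in which there are precedence constraints but no delays, and each job has one prescribed machine. Davies et al.\ conjectured that unit-length UMPS is NP-hard to approximate within $n^{\Omega(1)}$, which would have given Theorem~\ref{thm:main}, and they asked whether it has a polylogarithmic approximation instead. It does.

\begin{theorem}\label{thm:umps}
UMPS with $n$ unit-length jobs has an $O(\log^5 n)$-approximation algorithm running in expected polynomial time.
\end{theorem}

\subsection{A Brief History of the Problem}

\paragraph{Uniform delays.} When all delays are equal, polylogarithmic approximations were found by Davies et al.~\cite{DKRTZ20} and Maiti et al.~\cite{MRSSV20}. The problem is NP-hard to approximate better than $7/6$ already for unit lengths and unit delays~\cite{HLV94}.

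\paragraph{Non-uniform delays.} Rajaraman, Stalfa and Yang~\cite{RSY23} obtained polylogarithmic guarantees when the delays are sums of job and machine terms. For arbitrary delays, the lower bound of~\cite{DKRSTZ22} is inherited from job shops~\cite{MS11}, and those of~\cite{GRT26} come from hypergraph coloring.

\paragraph{Duplication.} If a job may be executed on several machines and their number is unbounded, a $2$-approximation exists for arbitrary delays~\cite{PY90}. By Theorem~\ref{thm:main}, forbidding duplication changes the achievable ratio from a constant to a polynomial.

\subsection{Discussion and Open Problems}

For unit lengths and unboundedly many machines there is an easy $\sqrt{2n}$-approximation. Guess the optimum $L$. Pairs with delay at least $L$ must share a machine, so they form connected components of at most $L$ jobs. Give each component its own machine, and process the at most $L$ levels of the partial order in turn, waiting $L$ time units after each. This takes time at most $2L^2$, while a single machine takes time $n$. The best possible ratio is therefore $n^{\Theta(1)}$ unless P${}={}$NP. Two questions remain.

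\begin{enumerate}
\item We do not determine the exponent. Our $\gamma$ is small, and we have not tried to compute it. Is the factor $n^{1/2-\epsilon}$ hard for every $\epsilon>0$?
\item The second conjecture of~\cite{DKRSTZ22} asserts $(\log n)^{1-\epsilon}$ hardness of unit-length UMPS on polylogarithmically many machines. It is compatible with Theorem~\ref{thm:umps}, and we leave it open.
\end{enumerate}

\subsection{Organization}

Section~\ref{sec:mwsa} defines MWSA and states its hardness. Section~\ref{sec:sched} deduces Theorems~\ref{thm:main} and~\ref{thm:m}. Section~\ref{sec:hard} proves the hardness of MWSA, and Section~\ref{sec:umps} proves Theorem~\ref{thm:umps}. Logarithms are to base two.

\section{The Minimum Width Satisfying Assignment Problem}\label{sec:mwsa}

\begin{definition}[MWSA]
The input is a formula $\cF$ with AND and OR gates and no negations, together with a partition of its variables into groups. A variable may occur many times. The \emph{width} of an assignment is the largest number of true variables in any one group. The objective is to find a satisfying assignment of minimum width.
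\end{definition}

With a single group this is the Minimum Monotone Satisfying Assignment problem, for which Dinur and Safra~\cite{DS04} proved NP-hardness of a factor $2^{(\log n)^{1-o(1)}}$. With many groups we obtain a polynomial gap.

\begin{theorem}\label{thm:mwsa}
Given a 3-CNF formula $\varphi$ on $N$ variables, without repeated clauses, and an integer $K\ge N$, one can construct in deterministic time $K^{O(1)}$ an MWSA instance $\cF$ such that:
\begin{enumerate}
\item if $\varphi$ is satisfiable, then $\cF$ has a satisfying assignment of width $1$;
\item otherwise, every satisfying assignment of $\cF$ has width greater than $K$.
\end{enumerate}
\end{theorem}

\section{Hardness of Scheduling With Non-Uniform Communication Delays}\label{sec:sched}

Let $\varphi$ have $N$ variables, let $2\le m\le N$, and let $\cF$ be given by Theorem~\ref{thm:mwsa} with $K=N^3$.

\step{Reduction} Turn $\cF$ into a multigraph with two terminals. An occurrence of a variable becomes an edge labeled by that variable, OR becomes series composition, and AND becomes parallel composition. By induction on the formula,
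\begin{equation}\label{eq:cut}
\text{an assignment satisfies $\cF$}\iff\text{deleting the edges with true labels separates the terminals.}
\end{equation}
Take vertices $t_1,\dots,t_m$, and for each $i<m$ place a fresh copy of this graph between $t_i$ and $t_{i+1}$. Fix an order on the variables of each group. We create the following unit-length jobs.
\begin{itemize}
\item Each vertex $u$ has an \emph{anchor} job $u^*$.
\item Each edge $e=uv$ has a job $e^-$ that \emph{belongs} to $u$ and a job $e^+$ that belongs to $v$.
\item Let $c$ be the number of jobs created so far. Each $t_i$ has $N^2c$ \emph{ballast} jobs that belong to it.
\end{itemize}
The number of jobs is $n=(mN^2+1)c=N^{O(1)}$. The precedence constraints are as follows.
\begin{itemize}
\item Every job belonging to $u$ precedes $u^*$, with delay $n$.
\item For every edge $e$, we have $e^-\prec e^+$ with delay $c$.
\item If $e$ and $f$ lie in the same copy, their labels lie in the same group, and the label of $e$ comes strictly before that of $f$, then $e^+\prec f^-$ with delay $0$.
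\end{itemize}
These relations are acyclic. All further pairs in their transitive closure have delay $0$.

\step{Completeness} Suppose that $\cF$ has a satisfying assignment of width $1$. In the copy between $t_i$ and $t_{i+1}$, delete the edges with true labels. Assign the component of $t_i$ to machine $i$ and the rest of the copy to machine $i+1$. By~\eqref{eq:cut}, each $t_i$ is consistently assigned to machine $i$. Put the anchor of each vertex, and the jobs belonging to it, on the machine of that vertex. No delay $n$ is then incurred.

Call a job \emph{late} if it is an anchor, a job $e^+$ with a true label, or a successor of such a job. Run the ballast first, in parallel. Next run the remaining jobs that are not late, one at a time in topological order. Wait $c$ time units, and run the late jobs one at a time in topological order.

If $e^-$ and $e^+$ are on different machines, then $e$ has a true label and $e^+$ is late. No earlier variable of the same group is true, so $e^-$ is not late. Hence all delays are respected, and the makespan is at most $(N^2+2)c$.

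\step{Soundness} Suppose that $\varphi$ is unsatisfiable and that some schedule, on any number of machines, has makespan less than $mN^2c$. This is less than $n$, so every job belonging to $u$ runs on the machine of $u^*$. Call it the machine of $u$. The total ballast is $mN^2c$, so some $t_i$ and $t_{i+1}$ have different machines.

In the copy between them, call an edge \emph{cut} if its ends have different machines, and set the labels of all cut edges to true. By~\eqref{eq:cut} this satisfies $\cF$, so some group has $K+1$ true variables. Choose a cut edge for each of them, in order. We obtain a chain
\[
e_1^-\prec e_1^+\prec e_2^-\prec e_2^+\prec\dots\prec e_{K+1}^-\prec e_{K+1}^+
\]
that incurs the delay $c$ at least $K+1$ times. Since $(K+1)c>mN^2c$, this is a contradiction.

\step{Parameter analysis} The gap between the two cases is at least $mN^2/(N^2+2)\ge m-2/N$. Taking $m=N$ proves Theorem~\ref{thm:main}, since $n=N^{O(1)}$. Fixing $m$, and adding unused variables so that $N>\max(m,2/\epsilon)$, proves Theorem~\ref{thm:m}. \qed

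\section{Hardness of Minimum Width Satisfying Assignment}\label{sec:hard}

We now prove Theorem~\ref{thm:mwsa}. Put $B=\lceil\log K\rceil$. By increasing $K$ we may assume that $B$ exceeds any given constant. All fields below have characteristic two and $2^{O(B)}$ elements. They are constructed by exhaustive search, and their elements are written as bit strings in a fixed basis.

\subsection{A Game With Lists}

Let $w\in\F_2^N$ be an unknown assignment. A \emph{query} is a linear map $Q\colon\F_2^N\to\F_2^r$ with $r\ge1$. A \emph{list system} assigns to every query $Q$ a set $L(Q)\subseteq\F_2^r$ of size at most $K$.

The game is played by a verifier, who knows the lists and has unlimited computing power, and a prover. The verifier makes \emph{announcements}, which are bit strings. A fixed \emph{decoder} reads the announcements made so far and determines when a query is asked and which one. The prover answers a query $Q$ with some $y\in L(Q)$. The \emph{position} is the system of all equations $Qw=y$ obtained so far. The verifier wins if the prover has no answer, if the position is inconsistent, or if it implies that all literals of some clause of $\varphi$ are false. The \emph{cost} of a play is the total length of the announcements and answers.

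The decoder has no access to the lists and must run in time $2^{O(B)}$. In the protocols below, the announcements are vectors, field elements, indices and tree nodes, together with $O(1)$ bits whenever the verifier chooses between cases. The queries are explicit functions of these announcements, and this specifies the decoder. The lists are used only to choose what to announce.

\begin{lemma}\label{lem:game}
There are a decoder and an absolute constant $C$ such that, if $\varphi$ is unsatisfiable, then for every list system the verifier has a strategy that wins at cost at most $CB$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:mwsa} from Lemma~\ref{lem:game}]
Form the tree of all plays of cost at most $CB$, allowing every $y\in\F_2^r$ as an answer. It has size $2^{O(B)}$. Replace each move of the verifier by an AND over the announcements. Replace each query $Q$ by $\bigvee_y(z_{Q,y}\wedge\cF_y)$, where $z_{Q,y}$ is a variable and $\cF_y$ is the formula for the subtree below the answer $y$. A leaf is false if the verifier has won there, which is decided by Gaussian elimination. It is true if the play ends otherwise or would exceed the budget. For each linear map $Q$, the variables $z_{Q,y}$ form one group.

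If $w$ satisfies $\varphi$, set $z_{Q,y}$ to true exactly when $y=Qw$. This has width $1$ and satisfies the formula. Conversely, an assignment of width at most $K$ defines the lists $L(Q)=\{y:z_{Q,y}\text{ is true}\}$. If $\varphi$ is unsatisfiable, the winning strategy for these lists shows that the formula is false.

Finally, remove the constants by simplification. If the whole formula becomes constant, we have decided $\varphi$, and we output a single variable or an AND of $K+1$ variables from one group, as appropriate.
\end{proof}

The following notion is the key to Lemma~\ref{lem:game}.

\begin{definition}
Let $A\colon\F_2^N\to\F_2^\ell$ be a linear map known to the decoder. A play has \emph{bound $A$ to $x\in\F_2^\ell$} if, in every continuation of the play, whenever the position implies $(Aw)_j\ne x_j$ for some $j$, the verifier can win at additional cost $O(B)$. We call this \emph{opening} the binding.

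A length $\ell=\ell(B)$ is \emph{bindable} if the following holds for every such $A$ and every list system. There is a set $\cX(A)\subseteq\F_2^\ell$ of size $2^{O(B)}$, depending only on $A$ and the lists, such that from any position the verifier can, at cost $O(B)$, either win or bind $A$ to a member of $\cX(A)$.
\end{definition}

The implied constants may depend on the function $\ell$, but not on $A$, $\varphi$ or the lists. By padding with zeros, every length below a bindable one is bindable. We say that length $O(f)$ is bindable if $cf$ is bindable for every constant $c$.

\begin{lemma}\label{lem:search}
Suppose that $A$ is bound to $x\in\F_2^\ell$, where $\ell\le2^{O(B)}$. Suppose also that a query $HA$, with $H$ a linear map known to the decoder, has received an answer other than $Hx$. Then the verifier can win at additional cost $O(B)$.
\end{lemma}

\begin{proof}
The verifier announces a row $\alpha$ of $H$ on which the answer differs from $Hx$. The position then implies $\sum_{j\in I}\alpha_j(Aw)_j\ne\sum_{j\in I}\alpha_jx_j$, where $I$ is the interval of all coordinates. The verifier asks for the sum over the left half of $I$. One of the halves inherits the inequality, and the verifier announces it and repeats. After $\lceil\log\ell\rceil$ steps of constant cost, the position implies $(Aw)_j\ne x_j$ for some $j$, and the verifier opens the binding.
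\end{proof}

\subsection{Binding $B\log B$ Bits}

For $S\subseteq\F_2^n$, let $E(S)$ be the number of quadruples in $S^4$ with $s_1+s_2=s_3+s_4$. We use two results from additive combinatorics, in which $\kappa\ge2$ and the implied constants are absolute.

\begin{theorem}[Balog--Szemer\'edi--Gowers~\cite{BS94,Gow98}]\label{thm:bsg}
If $E(S)\ge|S|^3/\kappa$, then some $S'\subseteq S$ has $|S'|\ge\kappa^{-O(1)}|S|$ and $|S'+S'|\le\kappa^{O(1)}|S'|$.
\end{theorem}

\begin{theorem}[Gowers--Green--Manners--Tao~\cite{GGMT25}]\label{thm:pfr}
If $S'\subseteq\F_2^n$ is nonempty and $|S'+S'|\le\kappa|S'|$, then $S'$ is covered by at most $2\kappa^{12}$ cosets of a subspace of size at most $|S'|$.
\end{theorem}

Suppose that for each $a\in\F_2^D$ we have a set $L_a\subseteq\F_2^D$ of size at most $K$. Call $y\in L_a$ \emph{stable} if $y\in L_b+L_{a+b}$ for every $b\in\F_2^D$. Given a set $\Pi$ of affine maps $\F_2^D\to\F_2^D$, call $a$ \emph{clean} if every stable $y\in L_a$ equals $\pi(a)$ for some $\pi\in\Pi$.

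\begin{lemma}\label{lem:affine}
There is an absolute constant $c_0$, independent of $D$, such that for some $\Pi$ with $|\Pi|\le2^{c_0B}$, at least $9/10$ of the points $a$ are clean.
\end{lemma}

\begin{proof}
Let $\Gamma=\{(a,y):y\in L_a\}$, so that $|\Gamma|\le K2^D$. Start with $\Pi=\emptyset$. While more than $1/10$ of the points are not clean, choose for each such $a$ a stable $y\in L_a$ not covered by $\Pi$. Let $S$ be the set of these pairs $(a,y)$. Then $2^D/10\le|S|\le2^D$.

By stability, at least $|S|2^D$ pairs $(s,g)\in S\times\Gamma$ have $s+g\in\Gamma$. Let $E(S,\Gamma)$ count the solutions of $s+g=s'+g'$ with $s,s'\in S$ and $g,g'\in\Gamma$. Two applications of Cauchy--Schwarz give
\[
\frac{(|S|2^D)^2}{|\Gamma|}\le E(S,\Gamma)\le\sqrt{E(S)E(\Gamma)}\le\sqrt{E(S)|\Gamma|^3}.
\]
Thus $E(S)\ge|S|^3/(10K^5)$. By Theorems~\ref{thm:bsg} and~\ref{thm:pfr}, some coset of a subspace $H$ with $|H|\le2^D$ contains $K^{-O(1)}2^D$ points of $S$.

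These points have distinct first coordinates. Hence the projection of $H$ to the first coordinate has a kernel of size $K^{O(1)}$, and the coset is covered by the graphs of $K^{O(1)}$ affine maps. One of these graphs contains $K^{-O(1)}2^D$ points of $S$. Add that map to $\Pi$. Each round covers $K^{-O(1)}2^D$ new points of $\Gamma$, so there are $K^{O(1)}$ rounds.
\end{proof}

\begin{lemma}\label{lem:base}
Length $O(B\log B)$ is bindable.
\end{lemma}

\begin{proof}
Let $\ell=cB\log B$. Put $\rho=(3c_0+1)B$ and $k=\lceil\frac12\log B\rceil$. Choose an even $r=\Theta(\sqrt B)$ so large that $kr^2/2\ge\ell$ and $D:=r2^k\ge28\rho$. Then $D=O(B)$ and $r^2=O(B)$.

\step{Encoding} View a string $u$ of $r^2/2$ bits as $(u_0,\dots,u_{r/2-1})\in\F_{2^r}^{r/2}$. Let $G(u)$ be the $r\times r$ binary matrix of the map $\xi\mapsto\sum_iu_i\xi^{2^i}$ on $\F_{2^r}$. This is the rank-metric code of Delsarte~\cite{Del78} and Gabidulin~\cite{Gab85}. It is linear in $u$, and counting roots shows that $\rk G(u)>r/2$ for $u\ne0$. Let $W(u)$ be the block diagonal matrix with $2^k$ blocks equal to $G(u)$. Then $\rk W(u)>D/2\ge14\rho$ for $u\ne0$.

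Pad $X=Aw$ with zeros and split it into strings $X_1,\dots,X_k$ of $r^2/2$ bits. Let $M(X)$ be the $D\times D$ block diagonal matrix whose block with index $s\in\F_2^k$ is $G(\sum_is_iX_i)$. Let $\sigma_i$ be the permutation matrix that exchanges the blocks $s$ and $s+e_i$ for all $s$. Then
\begin{equation}\label{eq:decode}
M(X)+\sigma_iM(X)\sigma_i=W(X_i).
\end{equation}
For $a\in\F_2^D$, let $Q_a$ be the query $w\mapsto M(Aw)a$, and let $L_a=L(Q_a)$. If the prover ever gives an unstable answer to some $Q_a$, the verifier wins by asking $Q_b$ and $Q_{a+b}$ for a suitable $b$. We may therefore assume that all answers to these queries are stable.

Take $\Pi$ from Lemma~\ref{lem:affine}, and write $\bar\pi$ for the linear part of an affine map $\pi$. For $\pi\in\Pi$, define $x(\pi)=(x^{(1)},\dots,x^{(k)})$ by letting $x^{(i)}$ be the string $u$ with
\begin{equation}\label{eq:close}
\rk\bigl(W(u)+\bar\pi+\sigma_i\bar\pi\sigma_i\bigr)\le7\rho,
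\end{equation}
or $0$ if there is none. At most one $u$ satisfies~\eqref{eq:close}. Let $\cX(A)$ consist of the strings $x(\pi)$ with the padding removed.

\step{Binding} The verifier announces a clean $a$ such that, for all $\pi,\psi,\chi\in\Pi$,
\begin{equation}\label{eq:a}
\rk(\bar\psi+\bar\chi)\le\rho\ \text{ and }\ \pi(a)+\chi(a)+\psi(0)\in\operatorname{Im}(\bar\psi+\bar\chi)\quad\Longrightarrow\quad\rk(\bar\pi+\bar\chi)\le2\rho.
\end{equation}
Such an $a$ exists. Indeed, if $\rk(\bar\pi+\bar\chi)>2\rho$, then for random $a$ the vector $\pi(a)+\chi(a)+\psi(0)$ is uniform on more than $2^{2\rho}$ values, so it lies in a given set of size at most $2^\rho$ with probability below $2^{-\rho}$. The total failure probability is at most $1/10+2^{3c_0B-\rho}<1$.

The verifier asks $Q_a$. The answer is $y=\pi(a)$ for some $\pi\in\Pi$, which we fix. We claim that $A$ is now bound to $x(\pi)$.

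\step{Opening} Suppose that the position implies that some bit of $X_i$ differs from the corresponding bit of $x^{(i)}$. The verifier announces $i$ and asks for $X_i$. Unless the position becomes inconsistent, the answer $u$ differs from $x^{(i)}$, so $u$ violates~\eqref{eq:close}. The verifier now announces a vector $b$ with the following properties, where $b_1=b$ and $b_2=\sigma_ib$.
\begin{enumerate}
\item[(i)] The four points $b_1$, $a+b_1$, $b_2$, $a+b_2$ are clean.
\item[(ii)] For $\psi,\chi\in\Pi$ and $t\in\{1,2\}$, if $\psi(b_t)+\chi(a+b_t)=y$ then $\rk(\bar\psi+\bar\chi)\le\rho$.
\item[(iii)] For $\psi_1,\psi_2\in\Pi$, if $\psi_1(b_1)+\sigma_i\psi_2(b_2)=W(u)b$ then $\rk(W(u)+\bar\psi_1+\sigma_i\bar\psi_2\sigma_i)\le\rho$.
\end{enumerate}
An affine map whose linear part has rank above $\rho$ takes any given value with probability below $2^{-\rho}$. So a random $b$ fails with probability at most $4/10+3\cdot2^{2c_0B-\rho}<1$.

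The verifier asks $Q_{b_t}$ and $Q_{a+b_t}$ for $t=1,2$. By (i), the answers are $\psi_t(b_t)$ and $\chi_t(a+b_t)$ for some $\psi_t,\chi_t\in\Pi$. Suppose that the position is still consistent. Then $\psi_t(b_t)+\chi_t(a+b_t)=\pi(a)$, that is,
\[
\pi(a)+\chi_t(a)+\psi_t(0)=(\bar\psi_t+\bar\chi_t)b_t.
\]
By (ii) and~\eqref{eq:a}, we get $\rk(\bar\psi_t+\bar\chi_t)\le\rho$ and $\rk(\bar\pi+\bar\chi_t)\le2\rho$. Hence $\rk(\bar\pi+\bar\psi_t)\le3\rho$ for $t=1,2$. Consistency and~\eqref{eq:decode} also give the equation in (iii), and so its rank bound holds. Adding these three bounds shows that $u$ satisfies~\eqref{eq:close}, a contradiction. Thus the verifier has won. There were $O(1)$ announcements and answers, each of length $O(B)$.
\end{proof}

\subsection{Bootstrapping}

\begin{lemma}\label{lem:boot}
Let $d=d(B)$ and $h=h(B)$ be positive integers with $h(d+\log B)=O(B)$. If length $O(h2^dB)$ is bindable, then so is length $\ell=2^{dh}$.
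\end{lemma}

The idea is to place fingerprints on a tree and follow a wrong fingerprint down to a leaf. Asking for the fingerprints along the way would cost $\Omega(hB)$. The verifier instead asks for short hashes of them, and binds them all at once at the end.

\begin{proof}
Let $X=Aw$, and identify its coordinates $0,\dots,\ell-1$ with the leaves of a complete binary tree of depth $dh$. Let $J=\max(2^B,\ell)=2^{O(B)}$, and let $\F$ be the field of size $q=J^5$.

\step{Fingerprints} A \emph{string at $v$} is a bit string $u$ indexed by the leaves below the node $v$. For $\lambda\in\F$, put $u(\lambda)=\sum_ju_j\lambda^j$, the sum being over these leaves. Let $X_v$ be the restriction of $X$ to them, and let $L_{v,\lambda}$ be the list of the query $w\mapsto X_v(\lambda)$.

A string $u$ at an internal node $v$ is \emph{popular} if $u(\lambda)\in L_{v,\lambda}$ for at least $q/J$ values of $\lambda$. At a leaf, both bits are declared popular. Every node has fewer than $2J^2$ popular strings. Otherwise take $2J^2$ of them. Each accounts for at least $q/J$ of the at most $Jq$ pairs $(\lambda,y)$ with $y\in L_{v,\lambda}$, and any two share fewer than $J$ pairs. Inclusion--exclusion gives $Jq\ge2Jq-2J^5$, which is false.

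Given $\lambda_1,\dots,\lambda_6\in\F$, define the \emph{fingerprint} $f(u)=(u(\lambda_1),\dots,u(\lambda_6))$. We choose the six points so that the following hold at every node $v$.
\begin{enumerate}
\item[(F1)] Distinct popular strings at $v$ have distinct fingerprints.
\item[(F2)] If $u$ is a concatenation of popular strings at the two children of $v$, and $u(\lambda_i)\in L_{v,\lambda_i}$ for all $i$, then $u$ is popular.
\end{enumerate}
For independent uniform points, (F1) fails somewhere with probability at most $2J\cdot2J^4\cdot(J/q)^6$, and (F2) with probability at most $J\cdot4J^4\cdot J^{-6}$. So a good choice exists. To \emph{ask for the fingerprint of $v$} means to ask the six queries $X_v(\lambda_i)$.

\step{Binding} Let $\cX(A)$ consist of $0$ and the popular strings at the root. The verifier announces the six points and asks for the fingerprint of the root, receiving $y$. Let $x$ be the popular string with $f(x)=y$, or $0$ if there is none. We claim that $A$ is bound to $x$. For the rest of the proof, suppose that the position implies $X_j\ne x_j$.

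\step{Wrong values} A value in $\F^6$ at a node $v$ is \emph{explained} if it equals $f(u)$ for a popular string $u$ at $v$. This $u$ is unique by (F1). The value is \emph{wrong} if it is not explained, or if $j$ lies below $v$ and its explanation has $u_j=x_j$. The value $y$ at the root is wrong.

Suppose that some nodes are given values, the root being given $y$. A \emph{fault} is one of the following:
\begin{enumerate}
\item[(a)] a node with two different values;
\item[(b)] a value at a node $v$ whose $i$th coordinate is outside $L_{v,\lambda_i}$, for some $i$;
\item[(c)] a node and its two children, all with values, where the first value is not the sum of the other two;
\item[(d)] a leaf with a wrong value.
\end{enumerate}
A fault involves at most three nodes. If the verifier asks for their fingerprints, the prover cannot reproduce the faulty values and keep the position consistent. For (a) and (b), the answers are impossible. For (c), they contradict the linearity of $f$. For (d), the answer is either not the fingerprint of a bit, or it implies $X_j=x_j$.

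\begin{claim}\label{cl:descent}
If there is no fault, a node $v$ has a wrong value, and both its children have values, then one of the children has a wrong value.
\end{claim}

\noindent To see this, suppose that both children have explained values, and let $u$ be the concatenation of their explanations. The value at $v$ is $f(u)$ and its coordinates lie in the lists, so $u$ is popular by (F2). As this value is wrong, $j$ lies below $v$ and $u_j=x_j$. The child above $j$ therefore has a wrong value.

\step{Plans and records} A node is \emph{marked} if it is internal and its depth is divisible by $d$. Its \emph{block} is the set of its proper descendants at most $d$ levels below it. A \emph{plan} is a sequence $S=(v_1,\dots,v_t)$ of marked nodes, with $t\le2h$ and repetitions allowed, in which each node is the root or lies in the block of an earlier one. Each node of a plan can be announced with $O(d+\log h)=O(B/h)$ bits, so there are $2^{O(B)}$ plans.

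Let $A_S$ be the linear map that sends $w$ to the fingerprints $f(X_v)$ of all nodes in the blocks of $v_1,\dots,v_t$, block by block. Its length is at most some $\ell'=O(h2^dB)$, which is bindable. Any string $z$ of the same length as $A_Sw$ gives values to the nodes in these blocks, and we give the root the value $y$. Write $z^{\le t}$ for the part of $z$ that describes the first $t$ blocks.

A \emph{record} is a pair $(S,z)$ such that $S$ is a plan of length $2h$, $z\in\cX(A_S)$, and $z$ has no fault. There are at most $2^{C'B}$ records, for some constant $C'$. Put $R=2^{\lceil C'B/h\rceil+3}$, so that
\begin{equation}\label{eq:R}
2^{C'B}(2/R)^{2h}<R^{-h}.
\end{equation}
Let $\mathbb{K}$ be the smallest field of characteristic two with at least $R^2\ell'$ elements. Then $\log|\mathbb{K}|=O(B/h+d+\log B)=O(B/h)$. For $\mu\in\mathbb{K}$, the \emph{hash} of a bit string $z$ is $\sum_iz_i\mu^i$. Two distinct strings of the same length, at most $\ell'$, have equal hashes for at most an $R^{-2}$ fraction of the $\mu$.

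\step{Eliminating the records} The verifier builds a plan in $2h$ rounds. In round $t+1$, with current plan $S_t$, the verifier announces some $\mu$, asks for the hash of $A_{S_t}w$, and then announces $v_{t+1}$. The total cost is $2h\cdot O(B/h)=O(B)$.

A record $(S,z)$ is \emph{alive} after $t$ rounds if $S$ begins with $S_t$ and, for each $s<t$, the hash of $z^{\le s}$ in round $s+1$ equals the answer given in that round. Its \emph{progress} is the largest $p$ such that some node of depth $pd$ has a wrong value, counting only the root and the values in $z^{\le t}$. We have $0\le p<h$, since the root is wrong and no leaf is. Give the record weight $R^{-p}$, and let $\Psi_t$ be the total weight of the alive records. We show that the verifier can ensure
\begin{equation}\label{eq:pot}
\Psi_{t+1}\le2\Psi_t/R.
\end{equation}

Partition the alive records into classes according to $z^{\le t}$, and let $a_1,a_2,\dots$ be the weights of the classes. By averaging, the verifier can choose $\mu$ so that the sum of $a_ia_{i'}$ over ordered pairs of distinct classes with equal hashes is at most $\Psi_t^2/R^2$. Consider the classes that match the prover's answer. If there are none, then $\Psi_{t+1}=0$ for any choice of $v_{t+1}$. Otherwise let $a$ be their total weight and $a^*$ the largest weight among them. Then
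\[
(a-a^*)^2\le a^2-a^*a\le a^2-\sum_{\text{matching }i}a_i^2\le\Psi_t^2/R^2.
\]
So the matching classes other than the heaviest have total weight at most $\Psi_t/R$. These weights cannot increase, since progress never decreases.

All records in the heaviest class have the same progress $p$, and share a node of depth $pd$ with a wrong value. The verifier announces this node as $v_{t+1}$. Apply Claim~\ref{cl:descent} $d$ times inside its block. Every record of the class that stays alive now has progress at least $p+1$, so the class contributes at most $a^*/R\le\Psi_t/R$. This proves~\eqref{eq:pot}.

Since $\Psi_0\le2^{C'B}$, inequalities~\eqref{eq:R} and~\eqref{eq:pot} give $\Psi_{2h}<R^{-h}$. Every alive record has weight at least $R^{-h}$, so none is alive at the end.

\step{Winning} Let $S$ be the final plan. At cost $O(B)$, the verifier wins or binds $A_S$ to some $z\in\cX(A_S)$. The pair $(S,z)$ is not an alive record, which leaves two cases.

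If $z$ disagrees with one of the hash answers, the verifier wins by Lemma~\ref{lem:search}, because each hash query is a linear function of $A_Sw$. Otherwise $z$ has a fault, and the verifier asks for the fingerprints involved in it, other than that of the root. Either the verifier wins at once, or an answer differs from $z$ and the verifier opens the binding of $A_S$. The total cost is $O(B)$.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
Apply Lemma~\ref{lem:boot} with $d=1$ and $h=4\lceil\log B\rceil$. Its hypothesis is Lemma~\ref{lem:base}, and it shows that length $B^4$ is bindable. Apply it again with $d=\lceil\log B\rceil$ and $h=\lceil B/d\rceil$. Now $h(d+\log B)=O(B)$ and $h2^dB=O(B^3)$, so length $2^{dh}\ge N$ is bindable. Only two applications were needed, so all implied constants are absolute.

Thus at cost $O(B)$ the verifier wins or binds the identity map to some $x\in\F_2^N$. Since $\varphi$ is unsatisfiable, $x$ falsifies a clause. The verifier announces this clause and asks for its variables. If the answers agree with $x$, the verifier has won. If not, the verifier opens the binding.
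\end{proof}

This completes the proof of Theorem~\ref{thm:mwsa}, and with it the proofs of Theorems~\ref{thm:main} and~\ref{thm:m}.

\section{An Approximation Algorithm for UMPS With Unit Lengths}\label{sec:umps}

We prove Theorem~\ref{thm:umps}. Let $n\ge2$, and let $J(i)$ be the set of jobs that must run on machine $i$. The rounding adapts Feige's analysis of graph bandwidth~\cite{Fei00} and Rao's random embedding~\cite{Rao99}. The additional observation is that, along a precedence constraint, the difference of completion times bounds a symmetric distance. Perturbing the times by a Lipschitz function therefore preserves the order.

\step{Relaxation} Minimize $T$ over numbers $t_u\in[1,T]$ and metrics $d$ on the jobs, with $1\le d(u,v)\le T$ for $u\ne v$, subject to
\begin{align}
d(u,v)&\le t_v-t_u&&\text{for all }u\prec v,\label{eq:lp1}\\
\textstyle\sum_{v\in S}d(u,v)&\ge|S|^2/4&&\text{for all }i,\ u\in J(i),\ S\subseteq J(i)\setminus\{u\}.\label{eq:lp2}
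\end{align}
An optimal schedule has integer completion times $t_u$ without loss of generality, and gives a feasible solution with $d(u,v)=\max(1,|t_u-t_v|)$ for $u\ne v$. Constraints~\eqref{eq:lp2} are separated by sorting, so we can find a solution with $T\le\mathrm{OPT}\le n$ in polynomial time. By~\eqref{eq:lp2}, the $r$th nearest other job of $J(i)$ to $u\in J(i)$ is at distance at least $r/4$. Writing $H_n$ for the harmonic number,
\begin{equation}\label{eq:harm}
\sum_{v\in J(i)\setminus\{u\}}\frac1{d(u,v)}\le4H_n.
\end{equation}

\step{Clustering} Put $\delta=1/(8\log n)$. For each power of two $\Delta\in[1,T]$, we cover the jobs by $O(\log n)$ families of clusters. Each cluster has diameter at most $\Delta/2$, and two clusters of one family are more than $2\delta\Delta$ apart.

To build a family, work within the jobs not yet covered at scale $\Delta$. Pick a job, and grow a ball around it in steps of $2\delta\Delta$ until the next step would at most double its size. This takes at most $\log n$ steps. Make the ball a cluster, set aside the jobs that the next step would add, and continue with the rest. The family covers at least half of the uncovered jobs, so $O(\log n)$ families suffice. Over all scales there are $\beta=O(\log^2n)$ families.

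\step{Rounding} For a cluster $C$ at scale $\Delta$, put $g_C(u)=\max(0,\delta\Delta-d(u,C))$. Choose independent uniform $\xi_C\in[0,1]$, and set
\[
\tau_u=(\beta+1)t_u+\sum_C\xi_Cg_C(u).
\]
Within a family the functions $g_C$ have disjoint supports, so each family contributes a $1$-Lipschitz function with values in $[0,T]$. Hence $\tau_u\le(2\beta+1)T$. For $u\prec v$, constraint~\eqref{eq:lp1} gives
\[
\tau_v-\tau_u\ge(\beta+1)(t_v-t_u)-\beta d(u,v)\ge1.
\]
Put job $u$ in batch $\lfloor\tau_u\rfloor$, and run the $O(\beta T)$ batches in order. All precedence constraints are respected, and it remains to bound the number of jobs that one machine has in one batch.

\step{Analysis} Let $k=\lceil\log(2n)\rceil$, and fix distinct $v_1,\dots,v_k\in J(i)$. For $a\ge2$, let $d_a=\min_{b<a}d(v_a,v_b)$. Choose the scale $\Delta$ with $d_a/2<\Delta\le d_a$, and a cluster $C_a\ni v_a$ at that scale. Then $g_{C_a}(v_a)>\delta d_a/2$. For $b<a$ we have $g_{C_a}(v_b)=0$, because $d(v_b,C_a)\ge\Delta/2$. In particular, the clusters $C_a$ are distinct.

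Fix all the other random variables, and reveal $\xi_{C_2},\dots,\xi_{C_k}$ in order. The times $\tau_{v_b}$ with $b<a$ are determined before $\xi_{C_a}$ is revealed, and $\tau_{v_a}$ is then uniform on an interval of length greater than $\delta d_a/2$. So all $k$ jobs land in one batch with probability at most $\prod_{a\ge2}2/(\delta d_a)$.

Sum over $v_k,v_{k-1},\dots,v_2$ using~\eqref{eq:harm}, and then over $v_1$. With $Y=8kH_n/\delta=O(\log^3n)$, the expected number of ordered $k$-tuples of distinct jobs sharing a machine and a batch is at most $nY^k$. With probability at least $1/2$, their number is at most $2nY^k\le(2Y)^k$. A machine with $Z\ge2k$ jobs in one batch yields at least $(Z/2)^k$ such tuples. In that event, therefore, every batch takes time at most $4Y$. We repeat the rounding until this is so. The makespan is $O(\beta TY)=O(\mathrm{OPT}\cdot\log^5n)$. \qed

\end{document}
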